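\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{Bi-Lipschitz stability of Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inter}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\begin{document}

\begin{abstract}
We prove that an $\epsilon$-approximation between noncollapsed Alexandrov spaces of the same dimension lies within $C\epsilon$ of a $C$-bi-Lipschitz homeomorphism, where $C$ depends only on the dimension and on the lower bounds for curvature and volume.
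This replaces the Lipschitz homotopy equivalences of Fujioka, Mitsuishi and Yamaguchi by homeomorphisms, and proves the bi-Lipschitz stability conjecture attributed to Perelman.
We also show that every Alexandrov space is locally bi-Lipschitz homeomorphic to its tangent cones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $\mathcal A(n,D,v)$ be the class of $n$-dimensional Alexandrov spaces with curvature $\ge-1$, diameter $\le D$ and volume $\ge v$.
By Perelman's stability theorem (\cite{Per}, \cite{K}), two members of this class that are close enough in the Gromov--Hausdorff distance are homeomorphic.
Lipschitz control has been available only up to homotopy.
Mitsuishi and Yamaguchi \cite{MY} constructed Lipschitz homotopy equivalences, and Fujioka, Mitsuishi and Yamaguchi \cite[1.1]{FMY} made them quantitative.
They found $C=C(n,D,v)$ such that every $\epsilon$-approximation with $\epsilon<C^{-1}$ is $C\epsilon$-close to a $C$-Lipschitz map with a $C$-Lipschitz homotopy inverse, the homotopies being $C$-Lipschitz and of duration $C\epsilon$.

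We show that the homotopy inverse can be an actual inverse.

\begin{thm}\label{thm:main}
For every $n$ and $v>0$ there is $C=C(n,v)$ with the following property.
Let $M$ and $M'$ be $n$-dimensional Alexandrov spaces with curvature $\ge-1$, and suppose that $\vol B(x,1)\ge v$ for all $x\in M$.
Then every $\epsilon$-approximation $M\to M'$ with $\epsilon<C^{-1}$ is $C\epsilon$-close to a $C$-bi-Lipschitz homeomorphism $M\to M'$.
\end{thm}

The spaces may be noncompact and may have boundary.
By the Bishop--Gromov inequality the theorem applies to $\mathcal A(n,D,v)$, where it gives \cite[1.1]{FMY} with constant homotopies.
Since this class is compact, we obtain the following.

\begin{cor}\label{cor:main}
There is $C=C(n,D,v)$ such that the following hold.
\begin{enumerate}
\item If $M_i\to M$ in $\mathcal A(n,D,v)$, then $M_i$ is $C$-bi-Lipschitz homeomorphic to $M$ for all large $i$.
\item Every member of $\mathcal A(n,D,v)$ is $C$-bi-Lipschitz homeomorphic to one of finitely many spaces.
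\end{enumerate}
\end{cor}

In particular, a noncollapsed limit of closed Riemannian manifolds with a lower sectional curvature bound and an upper diameter bound is a Lipschitz manifold.
The proof also gives the Lipschitz form of the conical neighborhood theorem.

\begin{thm}\label{thm:cone}
Every point $p$ of an Alexandrov space has an open neighborhood that is bi-Lipschitz homeomorphic to the unit ball of the tangent cone at $p$, with $p$ corresponding to the vertex.
\end{thm}

Perelman claimed Corollary \ref{cor:main}(1), with a constant depending on $M$, but no proof was written.
It is recorded as a conjecture in the recent lectures of Kapovitch, Lebedeva and Petrunin \cite[after 7.20]{KLP}.
It is known when $M$ is almost regular everywhere \cite[9.8]{BGP}, and for surfaces (see \cite{Bu}).
The closest work in general is that of Alattar \cite{Al}, who proved a Lipschitz version of Perelman's gluing theorem for spaces that satisfy a Lipschitz deformation principle.

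\begin{rem}
The distance $C\epsilon$ has the optimal order, since an $\epsilon$-approximation may have jumps of size comparable to $\epsilon$.
The bi-Lipschitz constant must depend on $v$, and need not tend to $1$ as $\epsilon\to0$.
Indeed, a convex surface with a cone point of angle $\theta$ is a limit of smooth convex surfaces.
Comparing the lengths of small loops around that point shows that an $L$-bi-Lipschitz homeomorphism onto a smooth surface has $L^2\ge2\pi/\theta$.
Our constants are not effective, and we do not prove the version respecting extremal subsets.
\end{rem}

\subsection{Strategy}

The problem reduces to finding uniformly bi-Lipschitz charts for spaces $X$ close to a given cone $K$.
We order cones by the existence of noncontracting maps and consider a maximal cone $K=\R^k\times K_0$ for which this fails.
Toponogov comparison makes the blow-ups of $X$ increase in this order as the scale decreases.
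Hence, at each place, $X$ resembles $K$ down to a certain scale and has only strictly larger tangent cones below it.
The shortest paths to a fixed family of distant points identify $X$ with $K$ coherently at all places and all scales above this one.
It remains to construct charts on the balls of a Whitney covering and to glue them.
The covering can be colored with boundedly many colors, so the Lipschitz constants do not accumulate over the scales.

At the smallest scale one meets a nonnegatively curved space close to $K$.
If $k\ge1$ it splits, and induction on the dimension provides a chart.
If $k=0$, we show that it has a point whose distance function has no other critical points, and we construct the chart by bi-Lipschitz engulfing.

Several ingredients have earlier sources.
Section \ref{sec:ext} is Siebenmann's deformation theory \cite{Si} (after Edwards and Kirby \cite{EK}), with Sullivan's hyperbolic manifolds \cite{Su} in place of tori; see also \cite{SS}, \cite{TV1}, \cite{Al}.
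We include a proof because we need it for singular cones, with a closeness threshold that is independent of the Lipschitz constant.
Gluing over a colored Whitney covering is the method of Tukia and V\"ais\"al\"a \cite{TV2}.
The stopping scale is modeled on neck and bubble decompositions such as those in \cite{CJN}, \cite{LN}.
Lemma \ref{lem:cap} adapts Kwun's uniqueness of cone neighborhoods \cite{Kw}.
Lemma \ref{lem:cross} follows the diameter sphere theorem \cite{GS} and its suspension version \cite{Per}, and Lemma \ref{lem:center} is a variant of the soul construction \cite{CG}.
We do not use Perelman's stability or fibration theorems.

\step{Organization}
Section \ref{sec:pre} fixes the terminology.
Sections \ref{sec:ext} and \ref{sec:glue} treat the extension and gluing of embeddings.
Section \ref{sec:stab} states the local result, Theorem \ref{thm:stab}, and sets up its inductive proof.
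Sections \ref{sec:eng} and \ref{sec:bub} construct the charts at the smallest scale, and Section \ref{sec:neck} completes the induction.
Theorems \ref{thm:main} and \ref{thm:cone} are deduced in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

Alexandrov spaces are complete and finite-dimensional, and have curvature $\ge-1$ unless stated otherwise.
We use their basic theory as in \cite{BGP}, \cite{BBI}, including the splitting theorem and the Bishop--Gromov inequality.
We write $|xy|$ for distance, $B(A,r)$ and $\bar B(A,r)$ for open and closed neighborhoods, $\lambda X$ for the rescaled space, and $\Sigma_x$ and $T_xX$ for the space of directions and the tangent cone.
The set of directions of shortest paths from $x$ to a closed set $A$ is $\Uparrow_x^A$.

A \emph{cone} is a Euclidean cone $K=c\Gamma$ that is an Alexandrov space of nonnegative curvature.
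It is pointed at its vertex $o$, and we use the notation $|z|$, $\lambda z$ and $\langle z,z'\rangle$ as in a vector space.
We can write $K=\R^k\times K_0$, where $K_0$ contains no line.
We call $\R^k=\R^k\times\{o\}$ the \emph{axis}; it acts on $K$ by translations.
If $z$ is off the axis, then $T_zK$ splits off $\R^{k+1}$ and so is not isometric to $K$.

An \emph{$\epsilon$-approximation} is a map that changes distances by at most $\epsilon$ and has $\epsilon$-dense image.
Approximations between balls send center to center, and their images may leave the target ball by $\epsilon$.
Let $\mathcal X^n$ be the space of pointed $n$-dimensional Alexandrov spaces with the pointed Gromov--Hausdorff topology.
For a convergent sequence we fix approximations, and we say that maps \emph{converge to the identity} if they are $o(1)$-close to these.
Pointwise limits of maps that are not equicontinuous are taken along a nonprincipal ultrafilter.

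\subsection{Embeddings}

An \emph{$L$-embedding} is a homeomorphism $g$ between open subsets of proper geodesic spaces such that
\[\limsup_{y\to x}\frac{|g(x)g(y)|}{|xy|}\le L\]
for every $x$, and the same holds for $g^{-1}$.
An \emph{embedding} is an $L$-embedding for some finite $L$; thus all embeddings are open.
An $L$-embedding changes the lengths of curves by a factor at most $L$.
It is therefore locally $L$-bi-Lipschitz, and globally so if it is a bijection between the whole spaces.
The \emph{displacement} of $u:U\to X$, where $U\subset X$, is $\sup_x|xu(x)|$.
A map of displacement $\le\epsilon$ is injective if it is injective on sets of diameter $\le2\epsilon$.

\begin{lem}\label{lem:image}
If an embedding $g$ of $B(x,R)$ satisfies $|g(x)g(y)|\ge|xy|-\epsilon$ for all $y$, then its image contains $B(g(x),R-\epsilon)$.
\end{lem}

\begin{proof}
For $R'<R$, the frontier of the open set $g(B(x,R'))$ lies in the image of the sphere of radius $R'$.
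Hence it misses the connected set $B(g(x),R'-\epsilon)$.
\end{proof}

In particular, an embedding $X\to X$ of finite displacement is surjective.

\subsection{An order on pointed spaces}

For proper pointed spaces, write $(Y,y)\preceq(Y',y')$ if there is a noncontracting map $Y\to Y'$ that preserves the distance from the base point.

\begin{lem}\label{lem:order}
\begin{enumerate}
\item The relation $\preceq$ is closed under pointed convergence.
If $(Y,y)\preceq(Y',y')\preceq(Y,y)$, then both maps are surjective isometries.
\item Suppose $(Y_i,y_i)\to(Y',y')\preceq(Y,y)$.
Let $\Phi_i:B(y,R_i)\to Y_i$, where $R_i\to\infty$, preserve the distance from the base point and decrease distances by at most $o(1)$ on each bounded set.
Then a subsequence converges locally uniformly to a surjective isometry $Y\to Y'$.
\item Let $X_i$ have curvature $\ge-\kappa_i$, and let $0<s_i\le t_i$ with $\kappa_it_i^2\to0$.
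If the limits exist, then
\[\lim(t_i^{-1}X_i,x_i)\preceq\lim(s_i^{-1}X_i,x_i).\]
\end{enumerate}
\end{lem}

\begin{proof}
Closedness follows by taking pointwise limits.
A noncontracting self-map of a compact metric space is a surjective isometry \cite[\S1.6]{BBI}.
Applied to closed balls about the base point, this proves (1).

In (2), the pointwise limit $\Phi$ is a surjective isometry by (1).
If $z_i\to z$ and $\Phi_i(z_i)\to\Phi(w)$, then $|wz'|\ge|zz'|$ for all $z'$, so $w=z$.
Thus the convergence is locally uniform along the ultrafilter, hence along a subsequence.

For (3), send $w$ to the point at distance $(s_i/t_i)|x_iw|$ from $x_i$ on a shortest path to $w$, and apply Toponogov comparison.
\end{proof}

It follows that $(Y,y)\preceq T_yY$ if $Y$ has nonnegative curvature, and that $K\preceq T_zK$ for every point $z$ of a cone $K$.

A \emph{blow-up of $Y$ at $x$} is a limit $(Z,z)$ of $(r_i^{-1}Y,x_i)$, where $x_i\to x$ and $r_i\to0$.
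It satisfies
\begin{equation}\label{eq:blow}
T_xY\preceq(Z,z')\preceq T_{z'}Z\quad\text{for all }z'\in Z.
\end{equation}
To see this, lift $z'$ to $x_i'$, choose $t_i\to0$ with $t_i\gg r_i+|xx_i'|$, and apply Lemma \ref{lem:order}(3) at $x_i'$.

\subsection{Distance functions}

We call $\rho$ a \emph{distance function} if near each point $x$ of its domain it has the form $\dist_A+\mathrm{const}$, with $A$ closed and $x\notin A$.
It is then locally semiconcave, and $d_x\rho(\xi)=-\cos|\xi\Uparrow_x^A|$ for $\xi\in\Sigma_x$.
It is \emph{$c$-regular} at $x$ if $\max_{\Sigma_x}d_x\rho\ge c$, and \emph{regular} if this holds for some $c>0$.
By semiconcavity, a function that is regular on a compact set is $c$-regular on a neighborhood of it for some $c>0$.

\section{Extension of embeddings}\label{sec:ext}

We call a construction $u\mapsto v$ \emph{controlled} if there is a constant $a$, independent of $u$, such that it applies to every $L$-embedding $u$ of the given type with displacement $\epsilon<a^{-1}$, and produces an $aL^a$-embedding $v$ of displacement $\le a\epsilon$.
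It is essential that neither bound on the displacement involves $L$.
Composition, inversion and conjugation by a fixed bi-Lipschitz map are controlled.

\begin{dfn}
An open subset $O$ of a proper geodesic space $X$ has the \emph{extension property} if the following holds.
Let $U\subset O$ be open, $B\subset U$ compact, $A\subset X$ closed, and $W$ an open neighborhood of $A$.
Then there is a controlled construction that assigns to an embedding $u:U\to X$, equal to the identity on $W\cap U$, a homeomorphism $v$ of $X$ that is supported in a fixed compact subset of $U\setminus A$ and equals $u$ on a fixed neighborhood of $B$.
\end{dfn}

Here ``fixed'' means independent of $u$.
The map $v^{-1}u$ is then the identity on the part of $U$ lying in a fixed neighborhood of $A\cup B$.
We refer to replacing $u$ by $v^{-1}u$ as \emph{enlarging $A$ by $B$}.
Enlargements can be performed one after another.
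Hence the extension property is local, and it is invariant under embeddings.

\begin{prop}\label{prop:ext}
Suppose that in all Alexandrov spaces of dimension $<n$, every point has a neighborhood that embeds in its tangent cone.
Then $\R^m\times H$ has the extension property for every $m\ge0$ and every cone $H$ of dimension $\le n$.
\end{prop}

We use the following result.

\begin{thm}[Sullivan \cite{Su}; see also \cite{TV1}]\label{thm:Su}
For every $l\ge1$ there is a closed hyperbolic $l$-manifold $Q$ such that the complement of a point of $Q$ admits a smooth immersion into $\R^l$.
\end{thm}

Let $B^l(r)$ be the ball of radius $r$ about $0\in\R^l$.

\begin{lem}\label{lem:handle}
Let $H$ be a cone, $S\subset H$ a compact set with $\lambda S\subset S$ for $0\le\lambda\le1$, and $l\ge0$.
There is a controlled construction that assigns to an embedding $u:B^l(2)\times H\to\R^l\times H$, equal to the identity outside $B^l(2)\times S$, a homeomorphism $v$ of $\R^l\times H$ that is supported in $\bar B^l(1)\times S$ and equals $u$ over a fixed neighborhood of $0\in\R^l$.
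\end{lem}

\begin{proof}
For $l=0$ take $v=u$.
Let $l\ge1$.
All the maps constructed from $u$ below act as the identity, or as the indicated translation, at points whose $H$-coordinate is not in $S$.

\step{Step 1}
We first describe a conjugation that will be used twice.
Let $\beta$ be a diffeomorphism from a Riemannian manifold $N$ onto an open subset of $\R^l$.
Let $\lambda:N\to(0,1]$ be such that $\log\lambda$ is Lipschitz and $d\beta$ multiplies lengths by $\lambda$ up to a bounded factor.
Put
\[\Theta(x,y)=(\beta(x),\lambda(x)y),\quad(x,y)\in N\times H.\]
For bounded $y$, the map $\Theta$ multiplies lengths near $(x,y)$ by $\lambda(x)$ up to a bounded factor.
Hence $w\mapsto\Theta w\Theta^{-1}$ is controlled for embeddings $w$ that are the identity outside $N\times S$.
The conjugate is the identity outside $\beta(N)\times S$.
If $w$ has displacement $\epsilon$, the conjugate moves $\Theta(x,y)$ by $O(\epsilon\lambda(x))$.

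Suppose also that $\lambda(x)=O(\dist(\beta(x),E))$ for a closed set $E$ disjoint from $\beta(N)$, and extend the conjugate by the identity over $E\times H$.
Then the extended map and its inverse have pointwise Lipschitz constants $1+O(\epsilon)$ on $E\times H$.

\step{Step 2}
Let $\alpha:Q\setminus\{q\}\to\R^l$ be as in Theorem \ref{thm:Su}.
Identify a closed disc about $q$ with $\bar B^l(1)$, and use on it the coordinates $e^{-t}\omega$, $\omega\in S^{l-1}$.
Let $Q_0$ be the complement of the smaller disc $\bar B^l(e^{-10})$.
We may assume that $\alpha(Q_0)\subset B^l(1)$, and that $\alpha(q_0)=0$ for a point $q_0$ outside the larger disc.
The map $\alpha$ is uniformly bi-Lipschitz on balls of a fixed radius centered in $Q_0$.
So $u$ lifts to a controlled embedding $w:Q_0\times H\to Q\times H$ with $(\alpha\times1)w=u(\alpha\times1)$.

We fill in the missing disc.
Over $1/2<t<10$, regard $w$ as an embedding in the cylinder $(S^{l-1}\times H)\times\R$.
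Let $\tau$ be the translation $t\mapsto t+1$.
Let $s_1$ be the homeomorphism that changes only $t$, equals $\tau$ for $t\le3$ and the identity for $t\ge5$, and is linear in between.
Then $s_2=\tau s_1^{-1}$ is the identity for $t\le4$.
By Lemma \ref{lem:image},
\[G=s_2\,w\,s_1\,w^{-1}\]
is defined for $1<t<8$.
It equals $\tau$ for $6\le t<8$, and we extend it by $\tau$ to all $t>1$.
It is $O(\epsilon)$-close to $\tau$, and $Gw=w\tau$ for $1.1<t<2.5$.
Therefore the formulas
\[\bar w=G^jw\tau^{-j}\quad\text{on }\{1.1+j<t<2.5+j\},\quad j=0,1,2,\dots,\]
agree on the overlaps.
At most six factors of $G^j$ differ from $\tau$ at any point, so $\bar w$ is a controlled embedding of $\{t>1.1\}$.

Apply Step 1 to $\bar w$ with $\beta(\omega,t)=e^{-t}\omega$, $\lambda=\min\{1,e^{3-t}\}$ and $E=\{0\}$.
The result agrees with $w$ for $1.1<t<2.5$.
Together with $w$, it defines a controlled homeomorphism $w'$ of $Q\times H$ that equals $w$ over a neighborhood of $q_0$.

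\step{Step 3}
Lift $w'$ to a homeomorphism of $\mathbb H^l\times H$ with the same displacement.
Choose a diffeomorphism $\beta:\mathbb H^l\to B^l(1)$ that is the Poincar\'e model outside a compact set and, near a lift of $q_0$, is the covering map followed by $\alpha$.
This is possible by the disc theorem, after adjusting the orientation of the model.
Apply Step 1 with $\lambda=\min\{1,2(1-|\beta|)\}$ and $E=\R^l\setminus B^l(1)$.
This gives $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
We use induction on $\dim H$, and identify $\R^m$ with $\R^m\times\{o\}$.
The complement of $\R^m$ is empty if $\dim H=0$.
Otherwise it embeds locally in spaces $\R^{m+1}\times H'$ with $\dim H'=\dim H-1$.
So we can enlarge by any compact subset of $U\setminus\R^m$.

Let $U,B,A,W$ be given.
Choose a finite subcomplex $P$ of a cubical grid of $\R^m$ with $B\cap\R^m\subset P\subset U$, so fine that each of its cubes meeting $A$ lies in $W$.
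Add these cubes to $A$.
It suffices to enlarge $A$ by the other cubes, because the part of $B$ outside a neighborhood of $P$ is disjoint from $\R^m$.
Taking them in order of increasing dimension, we must enlarge $A$ by a $j$-cube $I$ with $I\cap A=\partial I$.

Write $\R^m=\R^j\times\R^l$, with $I\subset\R^j$ centered at $0$.
Choose concentric cubes $I'\subset\inter I''$ and $I''\subset\inter I$ with $I\setminus\inter I'\subset W$, interiors being taken in $\R^j$.
For small $s>0$ the box
\[V=I''\times\bar B^l(2s)\times\bar B(o,2s)\]
lies in $U\setminus A$, and its part over $I''\setminus\inter I'$ lies in $W$.
Add this part and $I\setminus\inter I'$ to $A$.
Then enlarge by the set of points of $V$ whose $H$-coordinate has norm $\ge s$.

Now $u|_V$ extends by the identity to an embedding of $B^l(2s)\times(\R^j\times H)$.
Apply Lemma \ref{lem:handle}, at scale $s$, to the cone $\R^j\times H$ and the set $S=I'\times\bar B(o,s)$.
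The resulting homeomorphism is supported in $\bar B^l(s)\times S$, which misses the original set $A$ and $I\setminus I'$, and it equals $u$ on a fixed neighborhood of $I'$.
This enlarges $A$ by $I$.
\end{proof}

\begin{lem}\label{lem:unif}
Suppose that $T$ is compact and $B(T,s)$ has the extension property.
Then one constant $a$ serves for $A=W=\emptyset$, all compact sets $B\subset T$, and $U=B(B,s)$.
\end{lem}

\begin{proof}
Fix a finite $s/4$-net in $T$, and let $N$ be the set of its points within $s/4$ of $B$.
Apply the extension property to $\bar B(N,s/4)\subset B(N,s/2)$.
There are only finitely many possible sets $N$.
\end{proof}

\section{Gluing at a variable scale}\label{sec:glue}

Fix $m=m(n)$ such that, in $n$-dimensional Alexandrov spaces and for $r\le1$, a ball of radius $3r$ contains at most $m$ disjoint balls of radius $r/300$.
Put $\sigma_n=1/(30m)$.

We say that $X$ is \emph{$a$-extendable at $(z,r)$} if the following holds for every compact $B\subset\bar B(z,r)$.
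Each $L$-embedding $B(B,\sigma_nr)\to X$ of displacement $\epsilon r$, where $\epsilon<a^{-1}$, agrees on $B$ with an $aL^a$-bi-Lipschitz homeomorphism of $X$ that is supported in $B(B,\sigma_nr)$ and has displacement $\le a\epsilon r$.

\begin{prop}\label{prop:glue}
For every $n$ and $a$ there is $C_1=C_1(n,a)$ with the following property.
Let $X,X'$ be $n$-dimensional Alexandrov spaces, $\Omega\subset X$ an open set, and $r\ge0$ a $1$-Lipschitz function on $X$ with $r\le1$ on $\Omega$.
Let $F$ map $\Omega\cup\bigcup_{z\in\Omega}B(z,r(z))$ to $X'$.
Suppose that $\eta<C_1^{-1}$, $L\ge1$, and:
\begin{enumerate}
\item $\bigl||F(z)F(z')|-|zz'|\bigr|\le\eta\max\{r(z),|zz'|\}$ for all $z,z'$;
\item if $z\in\Omega$ and $r(z)=0$, then for all small $t>0$ every point of $\bar B(F(z),t)$ is within $\eta t$ of $F(B(z,2t))$;
\item if $z\in\Omega$ and $r(z)>0$, then $X$ is $a$-extendable at $(z,r(z))$, and $F$ is $\eta r(z)$-close on $B(z,r(z)/2)$ to an $L$-embedding.
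\end{enumerate}
Then there is a $C_1L^{C_1}$-embedding $g:\Omega\to X'$ with $|g(z)F(z)|\le C_1\eta r(z)$ for all $z$.
\end{prop}

\begin{proof}
The implied constants below depend only on $n$ and $a$.
By (1),
\begin{equation}\label{eq:inj}
|F(z)F(z')|=O(\eta)(r(z)+r(z'))\quad\Longrightarrow\quad|zz'|=O(\eta)r(z).
\end{equation}

\step{Step 1}
Choose a maximal family of points $z_j\in\Omega\cap\{r>0\}$ such that the balls $B(z_j,r_j/100)$ are disjoint, where $r_j=r(z_j)$.
The balls $B_j=B(z_j,r_j/10)$ cover $\Omega\cap\{r>0\}$.
Write $tB_j=B(z_j,tr_j/10)$.
If $5B_i$ meets $5B_j$, then $r_i\le3r_j$.
Hence the indices can be given colors $1,\dots,m$ so that the balls $5B_j$ of each color are disjoint.
Let $g_j$ be the embedding of $5B_j$ given by (3), and put
\[t_c=2-c/m,\quad\Omega_c=\bigcup_{\text{color}(j)\le c}t_cB_j.\]

We construct embeddings $h_c:\Omega_c\to X'$ with $|h_c(z)F(z)|=O(\eta)r(z)$, starting from $\Omega_0=\emptyset$.
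Suppose that $h_c$ is given.
Let $\Omega'$ be the union of the balls $t_{c+1}B_i$ of colors $\le c$, and let $j$ have color $c+1$.
By Lemma \ref{lem:image} and \eqref{eq:inj}, the embedding $g_j^{-1}h_c$ is defined on $\Omega_c\cap3B_j$ and has displacement $O(\eta)r_j$.
Its domain contains the $\sigma_nr_j$-neighborhood of the closure of $\Omega'\cap2.5B_j$.
So it agrees on $\Omega'\cap2.5B_j$ with a homeomorphism $v_j$ supported in $3B_j$, of displacement $O(\eta)r_j$.

Define $h_{c+1}=h_c$ on $\Omega'$, and $h_{c+1}=g_jv_j$ on $t_{c+1}B_j$ for each $j$ of color $c+1$.
This is a local embedding with the required distance from $F$.
It is injective on $\Omega'$, and also on each $\Omega_{c+1}\cap2.5B_j$, where it equals $g_jv_j$.
By \eqref{eq:inj} it is injective.
After $m$ steps we have an embedding $h_m$ whose constant is at most a fixed power of $2L$.

\step{Step 2}
On $\Omega$, put $g=h_m$ where $r>0$ and $g=F$ where $r=0$.
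If $r(z)=0$, then $r(z')\le|zz'|$, and so
\[|g(z)g(z')|=(1+O(\eta))|zz'|\quad\text{for all }z'\in\Omega.\]
Thus $g$ is continuous and injective, and it and its inverse have the required pointwise Lipschitz bounds.

It remains to show that $g$ is open at a point $z$ with $r(z)=0$.
Let $\bar B(z,t)\subset\Omega$ and $|wg(z)|<t/10$, and let $z'$ minimize $|wg(\cdot)|$ on $\bar B(z,t)$.
Then $|zz'|<t/2$.
Suppose $g(z')\ne w$, and consider the points near $g(z')$ on a shortest path to $w$.
If $r(z')>0$, they are images of points near $z'$.
If $r(z')=0$, then by (2) the point at a small distance $s$ from $g(z')$ is within $O(\eta)s$ of $g(B(z',2s))$.
Both cases contradict minimality.
\end{proof}

\section{Stable cones}\label{sec:stab}

\begin{dfn}
A space $(Y,y)\in\mathcal X^n$ is \emph{stable} if there are $L$ and $(Z,z)\in\mathcal X^n$ such that every $(X,x)$ in some neighborhood of $(Y,y)$ in $\mathcal X^n$ admits an $L$-embedding $B(x,1/L)\to B(z,1)$.
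A point $y\in Y$ is \emph{good} if every $n$-dimensional cone $K\succeq T_yY$ is stable.
The space $Y$ is \emph{good} if all its points are.
\end{dfn}

Stability is an open condition.
If $(\lambda Y,y)$ is stable for some $\lambda\ge1$, then so is $(Y,y)$.
Hence $(Y,y)$ is stable whenever $T_yY$ is.
By \eqref{eq:blow}, every blow-up at a good point is a good space; this includes the tangent cone.

Our main task is to prove the following.

\begin{thm}\label{thm:stab}
Every cone is stable.
\end{thm}

This is clear in dimension $\le1$, where the small balls in question are intervals or points.

\begin{conv}\label{conv:ind}
Until the end of Section \ref{sec:neck}, we fix $n\ge2$ and assume Theorem \ref{thm:stab} in dimensions $<n$.
Thus all Alexandrov spaces of dimension $<n$ are good.
The results of this section and the next concern spaces of dimension $\le n$.
\end{conv}

\begin{lem}\label{lem:local}
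Let $y\in Y$ be a good point.
\begin{enumerate}
\item If $(Y_i,y_i)\to(Y,y)$ with $\dim Y_i=\dim Y$, then along a subsequence there are $L$-embeddings of a fixed neighborhood of $y$ into $Y_i$ that converge to the identity, with $L$ independent of $i$.
\item Some neighborhood of $y$ embeds in $T_yY$ and has the extension property.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) we use only that $(Y,y)$ is stable.
Let $h_i:B(y_i,1/L)\to B(z,1)$ be $L$-embeddings.
Lifting shortest paths shows that $h_i(B(x,t))\supset B(h_i(x),t/L)$ whenever $B(x,t)\subset B(y_i,1/L)$.
Consequently the $h_i$ are $L$-bi-Lipschitz on $B(y_i,s)$ for some $s=s(L)>0$.
A subsequence converges to an $L$-bi-Lipschitz map $h$ on $B(y,s)$, which inherits these inclusions and so is open.
The maps $h_i^{-1}h$ on $B(y,s/2L^2)$ are the desired embeddings.

Apply this to $(iY,y)\to T_yY$.
By Lemma \ref{lem:image}, we get an embedding of a ball of $T_yY$ onto a neighborhood of $y$.
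In dimensions $<n$ this verifies the hypothesis of Proposition \ref{prop:ext}.
Hence all cones of dimension $\le n$ have the extension property, and (2) follows.
\end{proof}

\begin{prop}\label{prop:compact}
Let $y\in Y$, and let $\Omega\subset Y$ be a bounded open set whose closure consists of good points.
For every $\eta>0$ there are $\epsilon>0$ and $L$ such that, if $\dim Y'=\dim Y$, every $\epsilon$-approximation $B(y,1/\epsilon)\to B(y',1/\epsilon)\subset Y'$ is $\eta$-close on $\Omega$ to an $L$-embedding.
\end{prop}

\begin{proof}
Otherwise there are $1/i$-approximations $F_i$ for which the conclusion fails with $L=i$.
By Lemma \ref{lem:local}, after passing to a subsequence, we can cover $\bar\Omega$ by finitely many open sets that have the extension property and carry $L$-embeddings $o(1)$-close to $F_i$, with $L$ independent of $i$.
Choose $r\in(0,1)$ such that each ball $B(z,3r)$, $z\in\Omega$, lies in one of them.
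By Lemma \ref{lem:unif}, Proposition \ref{prop:glue} applies with this constant $r$, a fixed $a$, and $\eta_i\to0$.
This is a contradiction.
\end{proof}

\begin{cor}\label{cor:chart}
If $p\in Y$ is good, there is an embedding $\phi$ of a ball about $o\in T_pY$ into $Y$ with $\phi(o)=p$.
\end{cor}

\begin{proof}
The cone $K=T_pY$ is good.
By Lemma \ref{lem:unif} and scaling, it is $a$-extendable at $(z,|z|)$ for a fixed $a$ and all $z\ne o$.
Fix $\eta<C_1^{-1}$, and let $\epsilon\ll\eta$.
Choose finitely many shortest paths from $p$ whose directions are sufficiently dense in $\Sigma_p$.
Let $F(t\xi)$ be the point at distance $t$ on one of these paths whose direction is nearest to $\xi$.
For all small $t$, the map $F$ is an $\epsilon t$-approximation $B(o,t/\epsilon)\to B(p,t/\epsilon)$.

Apply Proposition \ref{prop:glue} on a small ball about $o$, with $r(z)=|z|$.
Conditions (1) and (2) are immediate.
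Condition (3) follows from Proposition \ref{prop:compact} for $B(o,2)\subset K$ and the spaces $|z|^{-1}Y$.
\end{proof}

\section{Bi-Lipschitz engulfing}\label{sec:eng}

An \emph{isotopy} of $Y$ is a compactly supported family $\psi_t$, $0\le t\le1$, such that $\psi_0$ is the identity and $(y,t)\mapsto(\psi_t(y),t)$ is a bi-Lipschitz homeomorphism of $Y\times[0,1]$.
Given a function $\rho$, its \emph{gain} at $y$ is $\rho(\psi_1(y))-\rho(y)$.
The isotopy is \emph{$(\Lambda,\epsilon)$-ascending} if
\[|y\psi_t(y)|\le\Lambda\bigl(\rho(\psi_t(y))-\rho(y)\bigr)+\epsilon\quad\text{for all }y,t.\]
It then decreases $\rho$ by at most $\epsilon/\Lambda$, and it is $(\lambda\Lambda,\lambda\epsilon)$-ascending for $\lambda\ge1$.
When isotopies are run one after another, the errors $\epsilon$ add up.
If a point is at distance $\ell$ from its starting position after some of them, its total gain is at least $(\ell-\text{total error})/\Lambda$.

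\begin{prop}\label{prop:push}
For every $0<c\le1$ there is $\Lambda=\Lambda(n,c)\ge1$ with the following property.
Let $Y$ be good, $T\subset Y$ compact, and $\rho$ a $c$-regular distance function on $B(T,2d)$, where $d>0$.
Then for every $\epsilon>0$ there is a $(\Lambda,\epsilon)$-ascending isotopy, supported in $B(T,2d)$, with gain $\ge d/\Lambda$ on $T$.
\end{prop}

No bound on the Lipschitz constant of the isotopy is claimed or needed.
We prove the proposition by induction on $\dim Y$, together with the following consequence.

\begin{cor}\label{cor:eng}
Let $Y$ be good, $\rho=\dist_A$ and $0<s<s'$.
Suppose that $\rho^{-1}[s,s']$ is compact and $\rho$ is regular on it.
Then there is a bi-Lipschitz homeomorphism, supported in any given neighborhood of $\rho^{-1}[s,s']$, that maps $\{\rho\ge s\}$ into $\{\rho>s'\}$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:push} to $T=\rho^{-1}[s,s'+2d]$, with $d$ small and $\epsilon=d$.
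For $t\ge s$, the map $\psi_1$ sends $\{\rho\ge t\}$ into $\{\rho\ge\min\{t+d/\Lambda,s'+d\}\}$.
Take a high power of $\psi_1$.
\end{proof}

\subsection{Capping a collar}

\begin{lem}\label{lem:cap}
Let $Y$ be good, $c\Gamma$ a cone, and $e:\Gamma\times(1/2,6)\to Y$ an embedding.
Let $D_1$ be a compact set with frontier $e(\Gamma\times1)$ that meets the image of $e$ exactly in $e(\Gamma\times(1/2,1])$.
Put $D_t=D_1\cup e(\Gamma\times[1,t])$ and $D=\bigcup_{t<6}D_t$.
Suppose that $p\in\inter D_1$, and that for every neighborhood $V$ of $p$ there is a bi-Lipschitz homeomorphism $\psi$, supported in $\inter D_3$, with $\psi(p)=p$ and $\psi(D_2)\subset V$.
Then there is an embedding $\bar e$ of $B(o,6)\subset c\Gamma$ onto $D$ with $\bar e(t\gamma)=e(\gamma,t)$ for $t\ge4$.
\end{lem}

\begin{proof}
Rescale the chart of Corollary \ref{cor:chart} so that it maps $B(o,2)\subset T_pY$ into $D_1$, and compose it with a suitable $\psi^{-1}$.
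This gives an embedding $\phi:B(o,2)\to\inter D_3$ with $\phi(o)=p$ and $D_2\subset\phi(B(o,1))$.
Choose $\lambda\in(0,1)$ with $\phi(B(o,\lambda))\subset D_1$.

Let $G_1:D\to D$ be the identity on $D_1$ and change only the collar parameter, sending $t$ to $t-1$ for $t\ge3$ and $[1,3]$ linearly onto $[1,2]$.
Let $G_2$ be a bi-Lipschitz homeomorphism that is radial in the chart $\phi$, is supported in its image, and satisfies $G_2\phi(w)=\phi(\lambda w)$ for $|w|\le1$.
Then $G=G_2G_1$ has the following properties:
\begin{itemize}
\item $Ge(\gamma,t)=e(\gamma,t-1)$ for $t\ge4$, and $G(D_4)=D_3$;
\item $G(D_3)\subset\phi(B(o,\lambda))$;
\item $G\phi(w)=\phi(\lambda w)$ for $|w|<\lambda$.
\end{itemize}
In particular, the sets $G^j(D_4)$ shrink to $p$.
Define
\[e'(\gamma,t)=G^je(\gamma,t+j)\quad\text{whenever }j\ge0\text{ and }3\le t+j<6.\]
This is a locally bi-Lipschitz homeomorphism $\Gamma\times(-\infty,6)\to D\setminus\{p\}$.
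For $t<2$ it satisfies $\phi^{-1}e'(\gamma,t-1)=\lambda\phi^{-1}e'(\gamma,t)$.
Identify $(\gamma,t)$ with $\lambda^{-t}\gamma\in c\Gamma$.
Then $\phi^{-1}e'$ commutes with multiplication by $\lambda$ near the vertex, so it extends to an embedding across the vertex.
A piecewise smooth change of the radial parameter gives $\bar e$.
\end{proof}

\subsection{Moving the vertex of a cone}

\begin{lem}\label{lem:cross}
Let $Z=c\Sigma$ be a cone with $2\le\dim Z\le n$, and assume Corollary \ref{cor:eng} for $\Sigma$.
Let $\Xi\subset\Sigma$ be closed with $\max\dist_\Xi>\pi/2$, and put $f(t\xi)=-t\cos|\xi\Xi|$.
Then for every $\Lambda\ge1$ there is an isotopy $\tau_t$ of $Z$ such that $f\circ\tau_1>0$ on
\[J=\{y\in Z:|y|\le\Lambda f(y)\}.\]
\end{lem}

\begin{proof}
Let $\zeta$ be a farthest point from $\Xi$.
If $x\ne\zeta$, and $|x\Xi|\ge\pi/2$ or $|x\zeta|\le\pi/2$, then
\[\cos|\zeta\Xi|<\cos|x\Xi|\cos|x\zeta|.\]
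By hinge comparison, every shortest path from $x$ to $\zeta$ makes an angle $>\pi/2$ with every shortest path from $x$ to $\Xi$.
So both $\dist_\Xi$ and $\dist_\zeta$ are regular at $x$.
Apply the same argument to the set $\{\zeta\}$ and a farthest point $\zeta^*$ from it.
We conclude that $\dist_\zeta$ is regular on $\Sigma\setminus\{\zeta,\zeta^*\}$, and that $\dist_\Xi$ is regular on $O\setminus\{\zeta\}$, where $O=\{\dist_\Xi>\pi/2\}$.
In particular, $\zeta$ and $\zeta^*$ are unique.

Let $\phi$ be a chart at $\zeta$ as in Corollary \ref{cor:chart}, with image in $O\setminus\{\zeta^*\}$, and let $\Gamma$ be the space of directions at $\zeta$.
Choose a positive, strictly decreasing, piecewise linear function $R$ on $[1/2,6]$, with small values, and $s>0$ such that
\[\phi(\bar B(o,R(3)))\subset B(\zeta,s)\subset\phi(B(o,R(2))).\]
Consider the collar $e(\gamma,t)=\phi(R(t)\gamma)$ and the sets $D_t=\Sigma\setminus\phi(B(o,R(t)))$.
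Corollary \ref{cor:eng} for $\dist_\zeta$ verifies the hypothesis of Lemma \ref{lem:cap} with $p=\zeta^*$.
Hence $\Sigma$ is the union of two closed cones over $\Gamma$ glued along their bases.
That is, there is a bi-Lipschitz homeomorphism $h$ from the spherical suspension of $\Gamma$ onto $\Sigma$, which maps the closed upper hemisphere $S_+$ onto a neighborhood of $\zeta$ in $O$.

The set $J\cap\Sigma$ is a compact subset of $O$.
By Corollary \ref{cor:eng} for $\dist_\Xi$, a bi-Lipschitz homeomorphism supported in $O$ moves it into $h(S_+)$.
Composing $h$ with the inverse of this homeomorphism, we may assume that $J\cap\Sigma\subset h(S_+)\subset O$.

The cone over $h$ identifies $Z$, in a bi-Lipschitz way, with $\R\times c\Gamma$.
The half-space $\{s\ge0\}$ contains $J$, and $f>0$ on it except at $o$.
Let $\chi\ge0$ be a compactly supported $1/2$-Lipschitz function with $\chi(o)>0$, and put $\tau_t(s,y)=(s+t\chi(s,y),y)$.
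\end{proof}

\subsection{Proof of Proposition \ref{prop:push}}

We assume the proposition in dimensions less than $\dim Y$.

\step{Step 1: blow-ups}
Suppose that $x_i\to x\in B(T,2d)$, $r_i\to0$, and
\[\bigl(r_i^{-1}Y,\ x_i,\ r_i^{-1}(\rho-\rho(x_i))\bigr)\to(Z,z,f).\]
Then $Z$ is good, and $f$ is concave and $1$-Lipschitz.
From each point of $Z$ there is a ray along which $f$ decreases at unit speed, so $f$ is a distance function.
For $c'<c$, semiconcavity gives a point $q$ near $x$ such that $\rho(\gamma(t))\ge\rho(\gamma(0))+c't$ for all unit-speed shortest paths $\gamma$ to $q$ starting near $x$.
Hence $f$ is $c$-regular everywhere.

After passing to a subsequence, one of the following holds:
\begin{enumerate}
\item[(a)] $Z=T_xY$ and $f=d_x\rho+\mathrm{const}$;
\item[(b)] $Z=\R\times N$ and $f(s,y)=\alpha s+f_0(y)$.
\end{enumerate}
Indeed, (a) holds if $d_i=|xx_i|=O(r_i)$.
If $d_i/r_i\to\infty$, we may assume that $x_i$ converges to some $\xi\in\Sigma_x$ under $d_i^{-1}Y\to T_xY$.
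Let $x_i^+$ converge to $2\xi$, and put $\alpha=d_x\rho(\xi)$.
The shortest paths from $x_i$ to $x$ and to $x_i^+$ converge to a line $\ell$ through $z$.
Semiconcavity gives $f(\ell(s))\ge\alpha s$ for all $s\in\R$.
Since $f(z)=0$ and $f$ is concave, equality holds.
Now split $Z$ along $\ell$.
On each parallel line, $f-\alpha s$ is concave and bounded, hence constant.
This proves (b).

If $Y$ is a cone, $\rho$ is homogeneous of degree one, and $x\ne o$, then (a) is a special case of (b), by the same argument for the radial line.
The same is true if $\dim Y=1$, since regularity then forces $Z=\R$.

\step{Step 2: reduction to blow-ups}
Consider the following property of $(Z,z,f)$, where $\lambda\ge1$.
\begin{itemize}
\item[$(M_\lambda)$] For every $\epsilon>0$ there is a $(\lambda,\epsilon)$-ascending isotopy, supported in $B(z,20)$, with gain $\ge1/\lambda$ on $B(z,3)$.
\end{itemize}
We show that if it holds for all blow-ups at points of $\bar B(T,d)$, then the proposition holds with $\Lambda$ depending only on $n$ and $\lambda$.

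Let $\epsilon_0>0$.
For all small $r$ and all $x\in\bar B(T,d)$, there is a $(\lambda,\epsilon_0r)$-ascending isotopy, supported in $B(x,21r)$, with gain $\ge r/2\lambda$ on $B(x,2r)$.
Otherwise we take a blow-up along a sequence of counterexamples, and conjugate the isotopy of $(M_\lambda)$ by the embeddings of Proposition \ref{prop:compact} to get a contradiction.

Let $T'\subset\bar B(T,d)$ be compact.
Color a maximal $r$-separated subset of $T'$ with $m_1=m_1(n)$ colors so that the balls $B(x,21r)$ of each color are disjoint.
Run the above isotopies color by color, with $\epsilon_0=1/4m_1$, and put $M=42m_1$.
The resulting isotopy $\psi^{T'}$ is supported in $B(T',Mr)$ and moves points by at most $Mr$.
A point of $T'$ starts within $r$ of a net point $x$.
When the color of $x$ is reached, it either lies in $B(x,2r)$ or has moved by at least $r$.
In both cases its total gain is at least $r/4\lambda$.

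Now put $T_j=\bar B(T,d-3Mrj)$, and run $\psi^{T_0},\psi^{T_1},\dots$ for $0\le j\le d/3Mr$.
If a point is outside $T_j$ when $\psi^{T_j}$ starts, it is afterwards outside the supports of all the later isotopies.
Thus at any moment a point has gone through some number $j$ of isotopies with gain $\ge r/4\lambda$ each, and has been moved by at most one more.
It has moved by at most $(j+1)Mr$, while $\rho$ has increased by at least $jr/4\lambda-Mr$.
For a point of $T$, the final value of $j$ is at least $d/4Mr$.
So for $\Lambda=20M\lambda$ and small $r$, the whole isotopy is $(\Lambda,O(r))$-ascending and has gain $\ge d/\Lambda$ on $T$.

\step{Step 3: case (b)}
If $|\alpha|\ge c/2$, use $(s,y)\mapsto(s+t\operatorname{sgn}(\alpha)\chi(s,y),y)$, where $\chi\ge0$ is $1/2$-Lipschitz, equals $1$ on $B(z,3)$, and vanishes outside $B(z,5)$.
This gives $(M_{2/c})$.

Suppose $|\alpha|<c/2$.
The function $f_0/\sqrt{1-\alpha^2}$ is $1$-Lipschitz, and decreases at unit speed along the projections to $N$ of the descending rays of $f$.
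So it is a distance function on $N$.
It is $c/2$-regular, because $f$ is $c$-regular.
Write $z=(0,y_0)$, and let $\psi_t$ be given by the induction hypothesis for $T=\bar B(y_0,3)$ and $d=1$.
Use $(s,y)\mapsto(s,\psi_{t\chi(s)}(y))$, where $\chi:\R\to[0,1]$ is Lipschitz, equals $1$ on $[-3,3]$, and vanishes outside $[-4,4]$.
This gives $(M_\lambda)$ with $\lambda=\lambda(n,c)$.

\step{Step 4: case (a)}
We may assume that $\dim Z\ge2$ and $f=d_x\rho$.
By Steps 1--3, the proposition holds for $(Z,f)$, with a constant $\Lambda_1=\Lambda_1(n,c)$, whenever $o\notin B(T,2d)$.
This proves $(M_{\Lambda_1})$ if $|z|\ge5$.
Otherwise it suffices to find, for small $\epsilon>0$, a $(\Lambda_1,O(\epsilon))$-ascending isotopy, supported in $B(o,15)$, with gain $\ge1/2\Lambda_1$ on $B(o,8)$.

For small $\sigma>0$, apply the proposition to $T=\{\sigma\le|y|\le12\}$ and $d=\sigma/4$.
Repeat the resulting isotopy $\lceil4/\sigma\rceil$ times, choosing it so that the total error is at most $\sigma$, and call the result $P$.
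A point $y\in B(o,10)$ gains at least $1/\Lambda_1$ under $P$ if it lies in $T$ at the start of every repetition, or if it lies outside $\bar B(o,12)$ at the start of one.
In the remaining case it lies in $B(o,\sigma)$ at the start of some repetition.
Then $y$ and its final position $y'$ satisfy
\begin{equation}\label{eq:stuck}
f(y)\le2\sigma,\qquad|y'|\le\Lambda_1f(y')+(\Lambda_1+2)\sigma.
\end{equation}

Take $\tau$ from Lemma \ref{lem:cross} for $\Lambda_1$, rescaled so that it is supported in $B(o,\epsilon)$.
By compactness there is $\epsilon'\in(0,\epsilon)$ such that
\[f\circ\tau_1>\epsilon'\quad\text{on}\quad\{|y|\le\Lambda_1f(y)+\epsilon'\}.\]
Choose $\sigma$ with $(\Lambda_1+2)\sigma<\epsilon'$, and run $P$, $\tau$, $P$ in this order.
This isotopy is $(\Lambda_1,O(\epsilon))$-ascending.
Suppose that a point of $B(o,8)$ gains less than $1/\Lambda_1$ in the first run of $P$.
Then it moves by less than $1+\sigma$, and by \eqref{eq:stuck} it lies in $B(o,10)\cap\{f>2\sigma\}$ after $\tau$.
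By \eqref{eq:stuck} again, it gains at least $1/\Lambda_1$ in the second run.
So every point of $B(o,8)$ has total gain $\ge1/\Lambda_1-O(\epsilon)$.
This proves $(M_{2\Lambda_1})$, and Step 2 completes the proof.
\qed

\section{Nonnegatively curved spaces near a maximal cone}\label{sec:bub}

Suppose that Theorem \ref{thm:stab} fails in dimension $n$.
The unstable $n$-dimensional cones lying above a given one form a compact set: cones of dimension $\le n$ form a compact set, $\preceq$ is closed and does not decrease dimension, and stability is open.
By compactness every chain in this set has an upper bound, so Zorn's lemma gives a maximal unstable cone.
We fix such a cone
\[K=c\Sigma=\R^k\times K_0,\]
with axis $\R^k$, until the end of Section \ref{sec:neck}.
By maximality and Lemma \ref{lem:order}(1), a point of an $n$-dimensional space is good if its tangent cone is $\succeq K$ and is not isometric to $K$.
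In particular, all points of $K\setminus\R^k$ are good.

Let $(Y,y)\in\mathcal X^n$ have nonnegative curvature.
A map $\Phi:K\to Y$ is \emph{radial} if it is noncontracting and maps each ray from $o$ isometrically onto a ray from $y$.

\begin{lem}\label{lem:center}
Suppose that a radial map $\Phi$ is an $\epsilon$-approximation $B(o,1)\to B(y,1)$, where $\epsilon<1/10$.
Then there is $p\in B(y,5\epsilon)$ such that $\dist_p$ is regular on $Y\setminus\{p\}$.
\end{lem}

\begin{proof}
For $\xi\in\Sigma$, let $b_\xi=\lim_{t\to\infty}(|\Phi(t\xi)\,\cdot\,|-t)$.
These functions are concave and vanish at $y$, so $S=\bigcap_\xi\{b_\xi\ge0\}$ is a closed convex set containing $y$.
A point at distance $5\epsilon$ from $y$ is within $\epsilon$ of some $\Phi(t\xi)$ with $t\ge4\epsilon$, and so is not in $S$.
Hence $S\subset B(y,5\epsilon)$.

Choose a sequence $b_1,b_2,\dots$ that is dense in $\{b_\xi\}$ for locally uniform convergence, and let $p$ maximize $\sum2^{-j}b_j$ on $S$.
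If $b_\xi(x)\ge b_\xi(p)$ for all $\xi$, then $x\in S$, and equality holds for all $\xi$.

Suppose that $\dist_p$ is not regular at some $x\ne p$.
Let $\gamma_\xi$ be the limit, along our ultrafilter, of shortest paths from $x$ to $\Phi(j\xi)$ as $j\to\infty$.
Then $b_\xi$ decreases at unit speed along $\gamma_\xi$.
Let $\alpha_\xi\le\pi/2$ be the distance from the direction of $\gamma_\xi$ to $\Uparrow_x^p$.
Hinge comparison gives
\[b_\xi(p)\le b_\xi(x)-|xp|\cos\alpha_\xi\le b_\xi(x).\]
Therefore $\alpha_\xi=\pi/2$ for all $\xi$.

By the monotonicity of comparison angles, the directions of the rays $\gamma_\xi$ define a noncontracting map $\Sigma\to\Sigma_x$.
So the level set $\{\dist_{\Uparrow_x^p}=\pi/2\}\subset\Sigma_x$ has positive $(n-1)$-dimensional measure.
On the other hand, for every small $t$, each of its points is at distance $t$ from the center of a $t$-ball that misses it.
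As the measure on $\Sigma_x$ is doubling, the level set has no density points.
This is a contradiction.
\end{proof}

\begin{prop}\label{prop:bub}
For every $0<\eta<1$ there is $\epsilon>0$ with the following property.
If $Y$ is good and a radial map $\Phi:K\to Y$ is an $\epsilon$-approximation $B(o,1/\epsilon)\to B(y,1/\epsilon)$, then $\Phi$ is $\eta$-close on $B(o,4)$ to an embedding.
\end{prop}

The Lipschitz constant of this embedding may depend on $Y$.

\begin{proof}
Suppose that $\Phi_j:K\to Y_j$ are counterexamples with $\epsilon_j\to0$.

\step{Case 1}
Let $k\ge1$.
The coordinate lines of $\R^k$ are mapped to mutually orthogonal lines, so $Y_j=\R^k\times N_j$.
Along a subsequence, $N_j$ converges to some $N$, and $\Phi_j$ converges to an isometry $K\to\R^k\times N$.
This isometry is the identity on the coordinate lines, so it is the product of the identity and an isometry $K_0\to N$.
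Since $\dim K_0<n$, Proposition \ref{prop:compact} gives embeddings of $B(o,5)\subset K_0$ into $N_j$ close to the latter isometry.
Their products with the identity of $\R^k$ give a contradiction.

\step{Case 2}
Let $k=0$, and put $\sigma=\eta/100$.
By Proposition \ref{prop:compact}, there are embeddings $e_j$ of the annulus $\{\sigma/2<|z|<4\}$ that are $o(1)$-close to $\Phi_j$.
Put
\[e(\gamma,t)=e_j(\sigma t\gamma),\qquad D_1=\bar B(y_j,3\sigma/4)\cup e_j(\{\sigma/2<|z|\le\sigma\}).\]
By Lemma \ref{lem:image}, for large $j$ these data have the form required in Lemma \ref{lem:cap}.
Let $p_j$ be given by Lemma \ref{lem:center}.
Then $|p_jy_j|\to0$, and
\[D_2\subset B(p_j,2.4\sigma),\qquad\bar B(p_j,2.6\sigma)\subset\inter D_3.\]
Apply Corollary \ref{cor:eng} to $\dist_{p_j}$, with $s'=2.5\sigma$ and $s$ arbitrarily small.
The inverse of the resulting homeomorphism fixes $p_j$ and maps $D_2$ into $B(p_j,s)$.
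Thus Lemma \ref{lem:cap} applies.
It gives an embedding of $B(o,4)$ that equals $e_j$ for $|z|\ge4\sigma$ and maps $B(o,4\sigma)$ into $B(y_j,5\sigma)$.
This embedding is $\eta$-close to $\Phi_j$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:stab}}\label{sec:neck}

Since $K$ is unstable, there are $(X_i,p_i)\to K$ in $\mathcal X^n$, with curvature $\ge-\kappa_i$ and $\kappa_i\to0$, such that
\begin{equation}\label{eq:bad}
\text{there is no $i$-embedding }B(p_i,1/10)\to B(o,1)\subset K.
\end{equation}
Indeed, otherwise such embeddings would exist, with a uniform constant, for all spaces near $K$ with curvature $\ge-\kappa$, for some $\kappa\in(0,1)$.
Since $\kappa^{-1/2}X$ is near $K$ whenever $X$ is near enough, $K$ would be stable.
We will contradict \eqref{eq:bad}.

\subsection{Coherent approximations}

Choose $R_i\to\infty$ so slowly that $\kappa_iR_i^4\to0$ and there is an $o(1)$-approximation $B(o,2R_i^2)\to B(p_i,2R_i^2)$.
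We omit the index $i$ from the following objects.
For $\xi\in\Sigma$, let $q_\xi\in X_i$ be the image of $R_i^2\xi$, and put
\[b_\xi=|q_\xi\,\cdot\,|-|q_\xi p_i|,\qquad f=(-b_{e_1},\dots,-b_{e_k}):X_i\to\R^k\subset K,\]
where $e_1,\dots,e_k$ is the standard basis of the axis.
For $x\in B(p_i,R_i)$, choose a shortest path from $x$ to each $q_\xi$, and let $\Phi_x(t\xi)$ be its point at distance $t\le R_i^2/2$ from $x$.
Put
\[F_x(z)=\Phi_x(z-f(x)).\]
Uniformly in $x$, $\xi$ and $\zeta$, the comparison angles satisfy
\begin{equation}\label{eq:angle}
\tilde\angle q_\xi xq_\zeta=|\xi\zeta|+o(1).
\end{equation}

Fix a metric inducing the pointed Gromov--Hausdorff topology.
We call $(x,s)$ \emph{$\delta$-conical} if $x\in B(p_i,R_i)$, $0<s\le1$, and $(s^{-1}X_i,x)$ is at distance less than $\delta$ from $K$.

\begin{lem}\label{lem:limit}
Suppose that $x_i\in B(p_i,R_i)$, $0<t_i\le3R_i$, and $(t_i^{-1}X_i,x_i)\to(Y,y)$.
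\begin{enumerate}
\item The pointwise limit $\Phi$ of $z\mapsto\Phi_{x_i}(t_iz)$ is a radial map $K\to Y$.
\item Suppose that $(x_i,s_i)$ is $\delta_i$-conical, where $s_i\le t_i$ and $\delta_i\to0$.
Then, along a subsequence, the convergence is locally uniform, $\Phi$ is a surjective isometry, and for each $\xi\in\Sigma$
\[t_i^{-1}(b_\xi-b_\xi(x_i))\to-\langle\xi,\Phi^{-1}(\cdot)\rangle.\]
In particular, $t_i^{-1}(f-f(x_i))$ converges to the projection onto the axis.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:angle} and the monotonicity of comparison angles, the rescaled maps decrease distances by at most $o(1)$ on bounded sets.
This proves (1); note that $K\preceq(Y,y)$ forces $\dim Y=n$.

In (2), Lemma \ref{lem:order}(3) gives $(Y,y)\preceq K$, and Lemma \ref{lem:order}(2) gives the assertions about $\Phi$.
Let $b$ be any limit of $t_i^{-1}(b_\xi-b_\xi(x_i))$, viewed on $K$ through $\Phi$.
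It is $1$-Lipschitz and $b(t\xi)=-t$, so
\[b(z)\le\lim_{t\to\infty}\bigl(|z\,(t\xi)|-t\bigr)=-\langle\xi,z\rangle.\]
Conversely, monotonicity gives $\tilde\angle q_\xi x_i\Phi_{x_i}(t_it\zeta)\ge|\xi\zeta|-o(1)$, and hence $b(t\zeta)\ge-t\cos|\xi\zeta|$.
\end{proof}

\begin{lem}\label{lem:neck}
For every $\epsilon>0$ there is $\delta>0$ such that the following hold for all large $i$.
Let $(x,s)$ be $\delta$-conical and $s\le t\le100$.
\begin{enumerate}
\item $\Phi_x$ is an $\epsilon t$-approximation $B(o,t/\epsilon)\to B(x,t/\epsilon)$.
\item If $(x',s')$ is $\delta$-conical, $s'\le t$, and $|f(x)-f(x')|\le t/\epsilon$, then $F_x$ and $F_{x'}$ are $\epsilon t$-close on $B(f(x),t/\epsilon)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a sequence of counterexamples with $\delta\to0$ and $i\to\infty$.
For (1), this contradicts Lemma \ref{lem:limit}.

For (2), rescale by $t_i'=\max\{t_i,|x_ix_i'|\}$.
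Lemma \ref{lem:limit} gives two isometries $\Phi,\Phi':K\to Y$, centered at the limits of $x_i$ and $x_i'$.
Put $z=\Phi^{-1}\Phi'(o)$.
Since $(K,z)$ is isometric to $(K,o)$, the point $z$ lies on the axis.
Hence
\[z=\lim\frac{f(x_i')-f(x_i)}{t_i'}.\]
In particular $|x_ix_i'|=|f(x_i)-f(x_i')|+o(t_i')$, so $t_i'/t_i$ is bounded.
Comparing the limits of $b_\xi$ for the two centers, we obtain
\[\langle\xi,\Phi^{-1}\Phi'(w)\rangle=\langle\xi,w\rangle+\langle\xi,z\rangle=\langle\xi,w+z\rangle\]
for all $\xi\in\Sigma$ and $w\in K$.
The functions $\langle\xi,\cdot\rangle$ separate the points of $K$, so $\Phi'(w)=\Phi(w+z)$.
Thus $F_{x_i}$ and $F_{x_i'}$ are $o(t_i)$-close on $B(f(x_i),t_i/\epsilon)$, a contradiction.
\end{proof}

\subsection{The stopping scale}

We choose the constants in the following order.
By Lemma \ref{lem:unif}, scaling and translation, there is $a$ such that $K$ is $a$-extendable at $(z,r)$ whenever $r>0$ and $r\ge\dist(z,\R^k)$.
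Put $\eta=(100C_1)^{-1}$, where $C_1=C_1(n,a)\ge1$.
Next choose $\epsilon\ll\eta$ so small that $10\epsilon$ is admissible, for the accuracy $\eta/4$, both in Proposition \ref{prop:bub} and in Proposition \ref{prop:compact} for the set
\[\Omega_0=\{z\in B(o,3):\dist(z,\R^k)>1/3\}\subset K.\]
Finally, take $\delta$ from Lemma \ref{lem:neck}, and let $i$ be large.

Define a function on $K$, depending on $i$, by
\[r(z)=\inf\{s+|zf(x)|:(x,s)\text{ is $\delta$-conical}\}.\]
It is $1$-Lipschitz.
Since $f(p_i)=o$ and $(p_i,s)$ is $\delta$-conical for each fixed $s$ and large $i$,
\[\dist(z,\R^k)\le r(z)\le|z|+o(1).\]

We define $F:B(o,2)\to X_i$ as follows.
If $r(z)>0$, choose a $\delta$-conical pair $(x_z,s_z)$ with $s_z+|zf(x_z)|<2r(z)$, and put $F(z)=F_{x_z}(z)$.
If $r(z)=0$, let $F(z)$ be a limit point of $F_x(z)$ along a minimizing sequence of pairs.
Lemma \ref{lem:neck}(2), at scale $2t$, shows that for every $\delta$-conical pair $(x,s)$,
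\begin{equation}\label{eq:F}
|F(z)F_x(z)|\le2\epsilon t\quad\text{if }s+|zf(x)|\le t\le50.
\end{equation}
In particular, $F$ is $O(\epsilon)$-close to $\Phi_{p_i}$, and the distances $|p_ix_z|$ are bounded.

We verify the hypotheses of Proposition \ref{prop:glue} for $\Omega=B(o,1/2)$.
Given $z\ne z'$, put $t=\max\{r(z),|zz'|\}$ and choose a $\delta$-conical pair with $s+|zf(x)|\le2t$.
By \eqref{eq:F} and Lemma \ref{lem:neck}(1), $F$ changes $|zz'|$ by at most $15\epsilon t$.
This gives (1).
If $r(z)=0$ and $t$ is small, choose a pair with $s+|zf(x)|\le\epsilon t$.
Then $F$ is $6\epsilon t$-close to $F_x$ on $B(z,2t)$, which gives (2).
The remaining condition (3) is the following lemma.

\begin{lem}\label{lem:charts}
There is $L$ such that, for all large $i$ and all $z\in\Omega$ with $t=r(z)>0$, the map $F$ is $\eta t$-close on $B(z,t/2)$ to an $L$-embedding.
\end{lem}

\begin{proof}
Put $x=x_z$.
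On $B(z,t/2)$, the map $F$ is $5\epsilon t$-close to $F_x$.
After translating by $-f(x)$ and rescaling by $t^{-1}$, this ball lies in $B(o,3)$, and $F_x$ becomes a $2\epsilon$-approximation on $B(o,2/\epsilon)$.
If $\dist(z,\R^k)\ge0.9t$, the ball lies in $\Omega_0$, and Proposition \ref{prop:compact} applies.

Suppose that the lemma fails.
Then, along a subsequence, there are points $z_i$ for which the required constants tend to infinity, and
\begin{equation}\label{eq:near}
\dist(z_i,\R^k)<0.9t_i,\quad\text{where }t_i=r(z_i).
\end{equation}
Put $x_i=x_{z_i}$.
We may assume that $(t_i^{-1}X_i,x_i)\to(Y,y)$.

We claim that $Y$ is good.
Let $y'\in Y$ be the limit of points $y_i'\in X_i$.
Lemma \ref{lem:limit}(1), applied at $y_i'$, gives
\[K\preceq(Y,y')\preceq T_{y'}Y.\]
If $y'$ is not good, then $T_{y'}Y$ is isometric to $K$, and hence so is $(Y,y')$.
By Lemma \ref{lem:limit}(2), the maps $t_i^{-1}(f-f(y_i'))$ subconverge to the projection onto the axis of $Y$.
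After moving $y'$ along the axis, we may therefore assume that $f(y_i')$ is $o(t_i)$-close to the projection of $z_i$ to $\R^k$.
Since $(Y,y')$ is still isometric to the cone $K$, the pair $(y_i',t_i/20)$ is $\delta$-conical for large $i$.
Hence
\[t_i=r(z_i)\le t_i/20+\dist(z_i,\R^k)+o(t_i),\]
contrary to \eqref{eq:near}.
This proves the claim.

The radial map $\Phi:K\to Y$ of Lemma \ref{lem:limit}(1) is a $10\epsilon$-approximation on $B(o,1/10\epsilon)$.
By Proposition \ref{prop:bub}, it is $\eta/4$-close on $B(o,4)$ to an embedding $\phi$, which does not depend on $i$.
Since $Y$ is good, Proposition \ref{prop:compact} gives, for large $i$, embeddings $\phi_i:B(y,5)\to t_i^{-1}X_i$ with a uniform constant that are $\eta/4$-close to the approximations.
Comparing on a finite $\epsilon$-net, we see that for infinitely many $i$ the rescaled map $\Phi_{x_i}$ is $O(\epsilon)$-close to $\Phi$ on $B(o,3)$.
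For these $i$, the embeddings $\phi_i\phi$ have a uniform constant and are $(\eta/2+O(\epsilon))$-close to the rescaled $\Phi_{x_i}$.
This contradicts the choice of $z_i$.
\end{proof}

Proposition \ref{prop:glue} now gives embeddings $g_i:B(o,1/2)\to X_i$, with a constant independent of $i$, that are $1/50$-close to $\Phi_{p_i}$.
By Lemma \ref{lem:image}, their images contain $B(p_i,1/10)$.
Their inverses contradict \eqref{eq:bad}.
This completes the induction and the proof of Theorem \ref{thm:stab}.
\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:cone}}\label{sec:main}

By Theorem \ref{thm:stab}, every Alexandrov space is good, and the results of Section \ref{sec:stab} hold in all dimensions.
Theorem \ref{thm:cone} follows from Corollary \ref{cor:chart} by restricting the chart to a smaller ball and rescaling the cone.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider all the pointed spaces $(r^{-1}M,x)$, where $M$ is as in the theorem, $x\in M$ and $0<r\le1$.
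By the Bishop--Gromov inequality, the volumes of their unit balls about the base point have a positive lower bound depending only on $n$ and $v$.
So every sequence of them has a subsequence converging to some $(Y,y)\in\mathcal X^n$.
We use this twice.

\step{Step 1}
There is $a=a(n,v)$ such that $M$ is $a$-extendable at $(x,r)$ for all $x\in M$ and $0<r\le1$.

Otherwise, take counterexamples with $a=i$ such that $(r_i^{-1}M_i,x_i)\to(Y,y)$.
Proposition \ref{prop:compact} gives $L_0$-embeddings $\phi_i:B(y,3)\to r_i^{-1}M_i$ that are $\sigma_n/100$-close to the approximations, with $L_0$ independent of $i$.
If $B$ is a compact subset of $\bar B(x_i,1)\subset r_i^{-1}M_i$, then $B'=\phi_i^{-1}(B)$ lies in $\bar B(y,2)$, and $\phi_i$ maps $B(B',\sigma_n/2)$ into $B(B,\sigma_n)$.
Conjugation by $\phi_i$ changes small displacements by a factor at most $L_0$, and Lipschitz constants by a factor at most $L_0^2$.
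So Lemma \ref{lem:unif} for $Y$ gives a constant $a$ independent of $i$, a contradiction.

\step{Step 2}
Put $\eta=(2C_1)^{-1}$, where $C_1=C_1(n,a)$.
There are $\epsilon_0\in(0,\eta)$ and $L$, depending only on $n$ and $v$, such that for $0<r\le1$ every $\epsilon_0r$-approximation $F:M\to M'$ is $\eta r$-close on each ball $B(x,r/2)$ to an $L$-embedding.

Otherwise, take counterexamples with $\epsilon_0\to0$ and $L\to\infty$.
Then $(r_i^{-1}M_i,x_i)$ and $(r_i^{-1}M_i',F_i(x_i))$ subconverge to the same $(Y,y)$, through approximations related by $F_i$.
Let $\phi_i$ and $\phi_i'$ be the embeddings of $B(y,1)$ into these spaces given by Proposition \ref{prop:compact} for the accuracy $\eta/10$.
The maps $\phi_i'\phi_i^{-1}$ give a contradiction.

\step{Step 3}
Let $F:M\to M'$ be an $\epsilon$-approximation with $\epsilon<\epsilon_0$.
By Steps 1 and 2, Proposition \ref{prop:glue} applies with $\Omega=M$ and the constant function $r=\epsilon/\epsilon_0$.
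It gives a $C_1L^{C_1}$-embedding $g:M\to M'$ that is $(\epsilon/\epsilon_0)$-close to $F$.
The map $g$ is open and proper, hence surjective.
Since $M$ and $M'$ are geodesic, $g$ is a $C_1L^{C_1}$-bi-Lipschitz homeomorphism.
\end{proof}

\end{document}
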